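\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\Qb}{\overline Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\conv}{conv}
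\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title[The Eisenbud--Goto conjecture for smooth toric varieties]{The Eisenbud--Goto conjecture for smooth projective toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\reg X\le\deg X-\codim X+1$ for every smooth nondegenerate projective toric variety $X$, in all dimensions and codimensions and over any field. The embedding need not come from a complete linear system, and the bound is attained in every dimension. We also prove the inequality for normal projective toric varieties that contain no line, and for those whose polytope is a simplex.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\Bbbk$. A closed subscheme $X\subseteq\PP^{n-1}_\Bbbk$ is \emph{$r$-regular} if $H^i(\mathcal I_X(r-i))=0$ for every $i>0$. The least such $r$ is the \emph{Castelnuovo--Mumford regularity} $\reg X$, and it bounds the degrees of the equations of $X$ and of their syzygies. Eisenbud and Goto \cite{EG} predicted that it is controlled by the degree.

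\begin{conjecture}\label{conj:EG}
A nondegenerate irreducible projective variety $X$ over an algebraically closed field satisfies
\begin{equation}\label{eq:EG}
\reg X\le\deg X-\codim X+1.
\end{equation}
\end{conjecture}

The inequality holds for arithmetically Cohen--Macaulay varieties \cite{EG}, for curves \cite{GLP}, and for smooth complex surfaces \cite{Laz}. Slightly weaker bounds hold for smooth complex threefolds and fourfolds \cite{Kwa}. McCullough and Peeva \cite{MP} found singular counterexamples. Two of the main classes left open by their work are smooth varieties and toric varieties; for the latter see also \cite{Stu}.

For toric varieties, Peeva and Sturmfels \cite{PS} proved \eqref{eq:EG} in codimension $2$, and Cranford, Peng and Srinivasan \cite{CPS} determined when equality holds there. The known cases in arbitrary dimension and codimension mostly require the polytope of $X$ to be a simplex. Under that assumption, Herzog and Hibi \cite{HH} treated smooth $X$, Nitsche \cite{Nit} treated seminormal coordinate rings, and Tran \cite{Tr2} treated very ample Fano simplices. Garc\'ia-Marco, Gimenez and Gonz\'alez-S\'anchez \cite{GGG} recently allowed one singular point in dimension at least $3$. For general polytopes, Hofscheier, Katth\"an and Nill \cite{HKN} proved the analogue of \eqref{eq:EG} for the normalization of the coordinate ring. The bounds on $\reg X$ itself in \cite{Stu,Tr1,CH} are in general much larger than \eqref{eq:EG}.

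In particular, the following case has remained open.

\begin{question}\label{q:main}
Does \eqref{eq:EG} hold for toric varieties that are smooth?
\end{question}

We use the term toric variety as in \cite{Stu,CPS}. Let $A\subseteq\ZZ^d\times\{1\}$ be a set of $n$ points that generates $\ZZ^{d+1}$, and let $P$ be its convex hull. The associated \emph{projective toric variety} is $X_A=\Proj\Bbbk[\NN A]\subseteq\PP^{n-1}$. It is nondegenerate of dimension $d$, and we always assume that it is not all of $\PP^{n-1}$. The set $A$ may omit lattice points of $P$. Our main result answers Question~\ref{q:main}.

\begin{theorem}\label{thm:main}
If $X=X_A$ is smooth, then $\reg X\le\deg X-\codim X+1$.
\end{theorem}

\begin{remark}
The bound is sharp in every dimension. Let $D\ge4$, and let $A$ be the Cayley configuration of $\{0,1,D-1,D\}$ and $d-1$ copies of $\{0,1\}$. Then $X_A$ is a smooth projected scroll of degree $D+d-1$ and codimension $d+1$. The integer $D-2$ is not a sum of $D-3$ elements of $\{0,1,D-1,D\}$, so $\reg X_A\ge D-1$ by Lemma~\ref{lem:reg} below. Thus equality holds.
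\end{remark}

It is not known whether $X_A$ is projectively normal when it is smooth and $A$ contains every lattice point of $P$; this is a question of Oda (see \cite{Tr1}). A positive answer would imply Theorem~\ref{thm:main} for those sets $A$ only. Our proof does not depend on it.

The method also applies to two classes of varieties with no restriction on their normal singularities.

\begin{theorem}\label{thm:normal}
Suppose $X=X_A$ is normal. If $X$ contains no line, or if $P$ is a simplex, then $\reg X\le\deg X-\codim X+1$.
\end{theorem}

Here normality refers to the variety and not to its coordinate ring. We do not settle Conjecture~\ref{conj:EG} for all toric varieties. By Lemma~\ref{lem:reg}, Theorem~\ref{thm:main} has the following consequence for sumsets, where $\Vol$ denotes normalized volume.

\begin{corollary}
Let $P\subseteq\RR^d$ be a smooth lattice polytope of dimension $d$. Suppose $A\subseteq P\cap\ZZ^d$ contains each vertex of $P$ and the lattice point next to it on each edge. Then every lattice point of $kP$ is a sum of $k$ points of $A$, for all $k\ge\Vol(P)-|A|+d+1$.
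\end{corollary}

The task is to bound the degree of a \emph{hole}, that is, a lattice point of the cone over $P$ that does not lie in $\NN A$. We build a given hole from a small one by adding vertices of $P$ one at a time. Each step produces a new hole from which at most one point of $A$ can be subtracted without leaving the cone. When $X$ is smooth, we construct a single triangulation of $P$ in which each of these holes accounts for its own unit of volume. The remaining volume that we need is found in the two-dimensional faces of $P$.

\subsection*{Outline}
Section~\ref{sec:prelim} fixes notation and recalls the algebra we need. Section~\ref{sec:reduction} reduces \eqref{eq:EG} to a count of special holes. Section~\ref{sec:simplices} carries out this count for Theorem~\ref{thm:normal} and for smooth combinatorial products of simplices. Section~\ref{sec:smooth} treats the other smooth polytopes, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:future} lists open problems.

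\section{Preliminaries}\label{sec:prelim}

Let $M=\ZZ^{d+1}$, graded by the last coordinate. Put $Q=\NN A$ and $\Qb=\cone(A)\cap M$, so that the holes are the elements of $\Qb\setminus Q$. We have $\deg X=\Vol(P)$ and $\codim X=n-d-1$, and we set
\[
\delta=\delta(A)\coloneqq\deg X-\codim X-1=\Vol(P)-n+d.
\]

The following descriptions are standard \cite{CLS}. The variety $X$ is normal if and only if
\begin{equation}\label{eq:normal}
\Qb\subseteq Q+\ZZ v\quad\text{for every vertex $v$ of $P$.}
\end{equation}
It is smooth if and only if, for every vertex $v$, the monoid generated by $A-v$ is freely generated by $d$ vectors $\eps_1,\dots,\eps_d$. In that case $P$ is simple and the $\eps_i$ are the primitive edge directions at $v$. The points $v+\eps_i$ belong to $A$, and we call them the \emph{neighbors} of $v$. Each $\gamma\in\Qb$ of degree $q$ can then be written uniquely as
\[
\gamma=qv+\xi_1\eps_1+\dots+\xi_d\eps_d,\qquad \xi_i\in\NN,
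\]
and we call the $\xi_i$ the \emph{coordinates of $\gamma$ at $v$}. Faces of $P$ inherit these properties.

Let $B\subseteq M$ be a finite set of points of degree $1$ that spans $M\otimes\RR$. Define $h_j(B)$ by
\[
\sum_{\gamma\in\cone(B)\cap M}z^{\deg\gamma}=\frac{\sum_jh_j(B)z^j}{(1-z)^{d+1}}.
\]
These numbers form the $h^*$-vector of $\conv(B)$. They are nonnegative, vanish for $j>d$, and sum to $\Vol(\conv B)$. By Stanley's monotonicity theorem \cite{Sta}, the $h^*$-vector of a lattice polytope is entrywise at least that of any lattice polytope it contains, of any dimension. Let $s$ be the largest $j$ with $h_j(A)\ne0$. Then $1\le s\le d$.

Call $\gamma\in\cone(B)\cap M$ \emph{$B$-minimal} if $\gamma-a\notin\cone(B)$ for all $a\in B$, and let $t_j(B)$ count the $B$-minimal points of degree $j$. Since $t_1(A)=|P\cap M|-n$ and $h_1(A)=|P\cap M|-d-1$, we have
\begin{equation}\label{eq:delta}
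\delta=t_1(A)+\sum_{j\ge2}h_j(A).
\end{equation}

The next formula is well known; compare \cite{Tr1}.

\begin{lemma}\label{lem:reg}
Suppose $X$ is normal. Then there are finitely many holes, and
\[
\reg X=\max\{s+1,\ m+2\},
\]
where $m$ is the largest degree of a hole, or $-\infty$ if there is none.
\end{lemma}

\begin{proof}
Let $R=\Bbbk[Q]$ and $\overline R=\Bbbk[\Qb]$. The monomials of the vertices generate an ideal of $R$ whose radical is the irrelevant ideal $\mathfrak m$. By \eqref{eq:normal} they act nilpotently on $\overline R/R$, which therefore has finite length. The ring $\overline R$ is Cohen--Macaulay \cite{Hoc}, so its regularity is $s$. The only local cohomology modules of $R$ that can be nonzero are $H^1_{\mathfrak m}(R)=\overline R/R$ and $H^{d+1}_{\mathfrak m}(R)=H^{d+1}_{\mathfrak m}(\overline R)$. Hence $\reg R=\max\{s,m+1\}$, and $\reg X=\reg R+1$.
\end{proof}

We also need a form of Castelnuovo's argument on general linear sections. For a coset $\cC$ of $\ZZ B$ in $M$, define $h_j(B,\cC)$ and $t_j(B,\cC)$ as above, counting only points of $\cC$. Let $e_B$ be the volume of $\conv(B)$ normalized with respect to $\ZZ B$.

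\begin{lemma}\label{lem:growth}
We have $t_j(B,\cC)\le h_j(B,\cC)$ and $\sum_jh_j(B,\cC)=e_B$. Suppose that $\cone(B)\cap\cC$ contains a point of degree less than $j$, and that $t_j(B,\cC)=h_j(B,\cC)$. Then $h_i(B,\cC)=0$ for all $i\ge j$.
\end{lemma}

\begin{proof}
The statement is combinatorial, so we may work over $\CC$. Write $h_j$ and $t_j$ for the two numbers. The $\CC[\NN B]$-module $N=\CC[\cone(B)\cap\cC]$ is a direct summand of $\CC[\cone(B)\cap M]$, so it is maximal Cohen--Macaulay. It has $t_j$ minimal generators in degree $j$. On the torus of $Y=\Proj\CC[\NN B]$ it is free of rank one, generated by any of its monomials.

Choose general linear forms $\ell_0,\dots,\ell_d$. Then $\ell_1,\dots,\ell_d$ cut $Y$ in a reduced set $\Gamma$ of $e_B$ points, which lie in the torus and off $\ell_0=0$. Moreover $\ell_0$ is a nonzerodivisor on $N/(\ell_1,\dots,\ell_d)N$. Setting $\ell_0=1$ identifies the graded pieces of this module with subspaces $W_0\subseteq W_1\subseteq\cdots$ that exhaust $\CC^\Gamma$, where $\dim W_j=h_0+\dots+h_j$. Thus $\sum_jh_j=e_B$.

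Let $V\subseteq\CC^\Gamma$ be the space of functions $\ell/\ell_0$ with $\ell$ linear. Then $W_{j-1}\subseteq VW_{j-1}\subseteq W_j$ and $t_j=\dim W_j/VW_{j-1}$, so $t_j\le h_j$. If equality holds, then $VW_{j-1}=W_{j-1}$. Since $V$ contains $1$ and separates the points of $\Gamma$, the subspace $W_{j-1}$ is an ideal of $\CC^\Gamma$. It contains the image of a monomial, which is a unit. So $W_{j-1}=\CC^\Gamma$.
\end{proof}

When $\ZZ B=M$ there is only one coset, and it contains $0$. We obtain the following corollary, whose last assertion is the main theorem of \cite{HKN}.

\begin{corollary}\label{cor:growth}
If $\ZZ B=M$, then $t_j(B)\le\max\{h_j(B)-1,0\}$ for all $j\ge1$. The $h^*$-vector of $\conv(B)$ has no internal zeros.
\end{corollary}

Together with \eqref{eq:delta}, this gives
\begin{equation}\label{eq:target}
t_1(A)+\sum_{j\ge2}\max\{h_j(A)-1,0\}=\delta-s+1.
\end{equation}

\section{Reduction to counting rigid holes}\label{sec:reduction}

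\begin{definition}
Let $\sigma$ be a set of vertices of $P$. A hole $\gamma$ is \emph{$\sigma$-rigid} if the set
\[
\{a\in A\mid\gamma-a\in\Qb\}
\]
is empty or consists of a single element of $\sigma$. We write $\cN_\sigma=\cN_\sigma(A)$ for the set of $\sigma$-rigid holes.
\end{definition}

\begin{proposition}\label{prop:chain}
For every hole $b$ there is an affinely independent set $\sigma$ of vertices such that $\deg b\le|\cN_\sigma|+s-1$.
\end{proposition}

\begin{proof}
By Carath\'eodory's theorem, $b=\sum_{v\in\sigma}\lambda_vv$ with $\lambda_v\ge0$ for some affinely independent set $\sigma$ of vertices. Put $b_0=\sum_{v\in\sigma}(\lambda_v-\lfloor\lambda_v\rfloor)v$. This point contributes to the $h^*$-vector of the simplex $\conv(\sigma)$ in degree $\deg b_0$, so $\deg b_0\le s$ by monotonicity. Choose a sequence $b_0,b_1,\dots,b_r=b$ in which each difference $b_i-b_{i-1}$ belongs to $\sigma$, and let
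\[
U_i=\{\gamma\in\Qb\mid b_i-\gamma\in Q\}.
\]
These sets are finite and nonempty, and $U_0\subseteq\dots\subseteq U_r$. They consist of holes, because $b\notin Q$. If $\gamma\in U_i$, $a\in A$ and $\gamma-a\in\Qb$, then $\gamma-a\in U_i$. In particular, an element of $U_0$ of least degree is $\sigma$-rigid.

We claim that $U_i\setminus U_{i-1}$ contains a $\sigma$-rigid hole for each $i\ge1$. Let $v=b_i-b_{i-1}$, and choose a linear form $\varphi$ with $\varphi(v)=0$ and $\varphi>0$ on $A\setminus\{v\}$. Among the elements of $U_i$ that minimize $\varphi$, take one of largest degree and call it $\gamma$. No $a\in A\setminus\{v\}$ has $\gamma-a\in\Qb$, since $\gamma-a$ would be an element of $U_i$ with a smaller value of $\varphi$. So $\gamma$ is $\sigma$-rigid. If $\gamma\in U_{i-1}$, then $\gamma+v\in U_i$, which contradicts the maximality of the degree. This proves the claim.

Hence $|\cN_\sigma|\ge r+1$, and $\deg b=\deg b_0+r\le s+|\cN_\sigma|-1$.
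\end{proof}

\begin{corollary}\label{cor:criterion}
Suppose $X$ is normal and
\begin{equation}\label{eq:count}
|\cN_\sigma|\le\delta-s+1
\end{equation}
for every affinely independent set $\sigma$ of vertices. Then $X$ satisfies \eqref{eq:EG}.
\end{corollary}

\begin{proof}
The hypothesis forces $s\le\delta+1$, and Proposition~\ref{prop:chain} gives $m\le\delta$. By Lemma~\ref{lem:reg}, $\reg X\le\delta+2$.
\end{proof}

\section{Simplices, their products, and varieties without lines}\label{sec:simplices}

In the first two cases, the rigid holes are just the nonzero $A$-minimal points.

\begin{proposition}\label{prop:simplices}
Inequality \eqref{eq:count} holds for all $\sigma$ in each of the following cases:
\begin{enumerate}
\item $X$ is normal and $P$ is a simplex;
\item $X$ is smooth and every $2$-face of $P$ has at most four vertices.
\end{enumerate}
\end{proposition}

\begin{proof}
We show that for every vertex $v$ and every $\gamma\in\Qb\setminus\NN v$,
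\begin{equation}\label{eq:move}
\gamma+v-a\in\Qb\quad\text{for some }a\in A\setminus\{v\}.
\end{equation}
This suffices. Indeed, if $\gamma'$ is a hole and $\gamma'-v\in\Qb$, then \eqref{eq:move} applied to $\gamma'-v$ shows that $\gamma'$ is not rigid. So every rigid hole is $A$-minimal, and $|\cN_\sigma|\le\sum_{j\ge1}t_j(A)$. Now apply Corollary~\ref{cor:growth} and \eqref{eq:target}.

(1) By \eqref{eq:normal}, $\gamma$ is an integer multiple of $v$ plus a nonempty sum of points of $A\setminus\{v\}$. Let $a$ be one of these points, and expand $\gamma+v-a$ in the basis of vertices. The coefficient of each vertex other than $v$ is nonnegative. So is the coefficient of $v$, because $v$ has coefficient at most $1$ in $a$.

(2) Replace $P$ by the smallest face whose cone contains $v$ and $\gamma$, so that all coordinates of $\gamma$ at $v$ are positive. A simple polytope whose $2$-faces have at most four vertices is combinatorially a product of simplices \cite[Theorem 2.1]{YM}. The primitive collections of its normal fan are then pairwise disjoint. By a theorem of Batyrev \cite[\S4]{Bat}, a smooth toric variety with such a fan is obtained from some $\PP^k$, with $k\ge1$, by repeatedly projectivizing sums of line bundles.

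The induced map of lattices sends $k+1$ of the primitive inner facet normals to the ray generators of $\PP^k$, and it sends the other normals to $0$. Exactly $k$ of these $k+1$ normals belong to facets through $v$. Their images form a basis, and we pull back one vector of the dual basis. The result is a primitive edge direction $\eps$ at $v$ that pairs to $0$ or $-1$ with the normal of every facet not containing $v$. Hence $\gamma-\eps\in\Qb$, and we may take $a=v+\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
By Corollary~\ref{cor:criterion} and Proposition~\ref{prop:simplices}, it remains to verify \eqref{eq:count} when $X$ contains no line and $P$ is not a simplex. Let $\sigma$ be an affinely independent set of vertices, and put $B=A\setminus\sigma$.

Consider an edge $[v,w]$ of $P$ with primitive direction $\eps$. It has lattice length at least $2$, since an edge of length $1$ corresponds to a line. By \eqref{eq:normal}, the points $v+\eps$ and $w-\eps$ belong to $A$. They are not vertices, so they belong to $B$. Their sum is $v+w$, so $v\in\ZZ B$ if and only if $w\in\ZZ B$. Some vertex lies outside $\sigma$, and the graph of $P$ is connected. Therefore $\ZZ B=M$.

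Next we show that every hole lies in $\cone(B)$. Let $\gamma\in\Qb\setminus\cone(B)$. Choose a linear form $\psi$ with $\psi\le0$ on $B$ and $\psi(\gamma)>0$, and let $v$ be a vertex that maximizes $\psi$ on $P$. Any other point of $A$ with $\psi>0$ would be a vertex, joined to $v$ by a path of edges on which $\psi>0$. This is impossible, because every edge contains a point of $B$. By \eqref{eq:normal}, $\gamma=kv+a_1+\dots+a_r$ with $k\in\ZZ$ and $a_i\in A\setminus\{v\}$. Applying $\psi$ gives $k>0$, so $\gamma\in Q$.

It follows that every $\sigma$-rigid hole is $B$-minimal. By Corollary~\ref{cor:growth} and monotonicity, the number of such holes in degree $j\ge2$ is at most
\[
t_j(B)\le\max\{h_j(B)-1,0\}\le\max\{h_j(A)-1,0\}.
\]
There are $t_1(A)$ holes of degree $1$, so \eqref{eq:count} follows from \eqref{eq:target}.
\end{proof}

\section{Rigid holes of smooth polytopes}\label{sec:smooth}

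Throughout this section $X$ is smooth and $\sigma$ is an affinely independent set of vertices. We also assume that $A$ consists only of the vertices of $P$ and their neighbors. This last assumption is removed in Section~\ref{sec:proof}.

\subsection{Moving toward a vertex}

The argument for varieties without lines breaks down when vertices of $\sigma$ are joined by edges of length $1$. The following lemma replaces it.

\begin{lemma}\label{lem:star}
Let $v\in\sigma$, and let $\psi$ be a linear form with $\psi(v)=1$, $\psi\le1$ on $\sigma$, and $\psi\le0$ on $A\setminus\sigma$. If $\gamma\in\Qb\setminus\NN v$ and $\psi(\gamma)\ge0$, then $\gamma-\eps_l\in\Qb$ for some primitive edge direction $\eps_l$ at $v$.
\end{lemma}

\begin{proof}
Let $q=\deg\gamma\ge1$, and let $\xi_1,\dots,\xi_d$ be the coordinates of $\gamma$ at $v$. They are not all zero. Put $\alpha_i=-\psi(\eps_i)\ge0$ and $I=\{i\mid\alpha_i<1\}$.

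\emph{Step 1: the vertices with $\psi>0$.} For $i\in I$, the neighbor $v+\eps_i$ has $\psi>0$, so it is a vertex in $\sigma$. Conversely, a vertex $w$ with $\psi(w)>0$ lies in $\sigma$, and its coordinates at $v$ vanish outside $I$. So $w$ is in the affine span of
\[
K=\{v\}\cup\{v+\eps_i\mid i\in I\}\subseteq\sigma.
\]
Since $\sigma$ is affinely independent, $w\in K$. Thus $K$ is exactly the set of vertices with $\psi>0$.

\emph{Step 2: the facets that meet $K$.} Let $\cG$ be the set of facets that meet $K$ but do not contain $v$. For $G\in\cG$, let $u_G$ be the primitive linear form on $M$ that vanishes on $G$ and is nonnegative on $P$. Smoothness at a vertex $v+\eps_i\in G$ gives $u_G(v)=1$. Hence $u_G(\eps_l)=u_G(v+\eps_l)-1\ge-1$ for all $l$. Put
\[
D_G=\{l\mid u_G(\eps_l)=-1\}.
\]
If $l\in D_G$, then $v+\eps_l$ is a vertex, and $G$ is the only facet through it that misses $v$. So the sets $D_G$ are pairwise disjoint.

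We claim that some $l$ with $\xi_l>0$ satisfies $u_G(\gamma-\eps_l)\ge0$ for all $G\in\cG$. Suppose not. Assign each $l$ with $\xi_l>0$ to one facet $G\in\cG$ with $u_G(\gamma-\eps_l)<0$, and let $E_G$ be the set of indices assigned to $G$. For $l\in E_G$ we have $u_G(\eps_l)>u_G(\gamma)\ge0$. If $E_G$ is nonempty and $l_0\in E_G$, then
\[
0>u_G(\gamma-\eps_{l_0})\ge q-\sum_{l\in D_G}\xi_l+\sum_{l\in E_G}\xi_l-1.
\]
Thus $\sum_{l\in D_G}\xi_l>\sum_{l\in E_G}\xi_l$. Summing over all $G$ with $E_G\ne\emptyset$ gives $\sum_l\xi_l>\sum_l\xi_l$, a contradiction.

\emph{Step 3: the remaining facets.} Take $l$ as in the claim, and let $x=(\gamma-\eps_l)/q$. This point satisfies the inequality of every facet that meets $K$, and $\psi(x)\ge0$. If $x\notin P$, then the segment from $v$ to $x$ leaves $P$ at a point with $\psi>0$, through a facet whose inequality $x$ violates. That facet has a vertex with $\psi>0$, so it meets $K$. This contradiction shows that $x\in P$.
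\end{proof}

\subsection{Rigid holes are box points}

Let $\omega\colon A\to\{0,1\}$ be the indicator function of $\sigma$. Fix a triangulation $\Sigma$ of $P$ with vertex set $A$ that refines the regular subdivision with heights $\omega$. For every simplex $\tau$ of $\Sigma$ there is then a linear form $\psi_\tau$ with
\[
\psi_\tau\le\omega\ \text{ on }A,\qquad \psi_\tau=\omega\ \text{ on the vertices of }\tau.
\]
Every $\gamma\in\Qb$ is uniquely a positive combination of the vertices of a simplex of $\Sigma$, where $0$ corresponds to the empty simplex. Call $\gamma$ a \emph{box point} if all its coefficients are less than $1$. Let $\cB$ be the set of nonzero box points, and let $\mu(\gamma)$ be the number of $d$-simplices of $\Sigma$ whose cones contain $\gamma$.

The normalized volume of a $d$-simplex is the number of box points in its cone, including $0$. Summing over $\Sigma$, as in Betke and McMullen \cite{BM}, gives
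\[
\Vol(P)=\mu(0)+\sum_{\gamma\in\cB}\mu(\gamma).
\]
The $d$-simplices can be ordered so that each one after the first shares a facet with an earlier one, and hence has at most one new vertex. So $\mu(0)\ge n-d$, and
\begin{equation}\label{eq:box}
\delta\ge\sum_{\gamma\in\cB}\mu(\gamma).
\end{equation}

\begin{proposition}\label{prop:box}
Every $\sigma$-rigid hole belongs to $\cB$.
\end{proposition}

\begin{proof}
Let $\gamma\in\cN_\sigma$ be a positive combination of the vertices of $\tau\in\Sigma$, and suppose some vertex $v$ of $\tau$ has coefficient at least $1$. Then $\gamma-v\in\Qb$, so $v\in\sigma$ by rigidity. The point $\gamma-v$ lies in the cone over $\tau$, so $\psi_\tau(\gamma-v)\ge0$. It is not in $\NN v$, because $\gamma$ is a hole. Lemma~\ref{lem:star} gives $\gamma-(v+\eps_l)\in\Qb$ for some neighbor $v+\eps_l$, which contradicts rigidity.
\end{proof}

Call $\gamma\in\cB$ \emph{spare} if $\mu(\gamma)\ge2$ or $\gamma\notin\cN_\sigma$. Proposition~\ref{prop:box} and \eqref{eq:box} give
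\begin{equation}\label{eq:spare}
|\cN_\sigma|\le\delta-\#\{\text{spare points}\}.
\end{equation}

\subsection{Spare points in two-dimensional faces}

Call a $2$-face \emph{large} if it has at least five vertices. We will find a spare point over each large face. The next lemma concerns an arbitrary planar configuration, which need not generate the lattice. Recall that for a polygon, $h_2$ is the number of interior lattice points.

\begin{lemma}\label{lem:planar}
Let $B\subseteq\ZZ^2\times\{1\}$ have at least four points, and suppose $\conv(B)$ is a polygon with an interior lattice point. Then $t_2(B)<h_2(B)$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lem:growth}, $t_2(B,\cC)=h_2(B,\cC)$ for every coset $\cC$ of $\ZZ B$. The same lemma shows that a coset meeting $\cone(B)$ in degree $0$ or $1$ has $h_2=0$. Such a coset has $h_0+h_1=e_B$, so it has $3h_0+h_1\ge e_B$ points of degree $1$ in the cone.

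Some coset $\cC$ has $h_2>0$. It has no points of degree $0$ or $1$ in the cone, and hence exactly $e_B$ points of degree $2$ there. Lattice polygons have unimodular triangulations, so one of these points is a sum $y+y'$ of lattice points of $\conv(B)$. The cosets of $y$ and $y'$ each have at least $e_B$ points in $\conv(B)$. The sum of these two sets has at least $2e_B-1$ elements and lies in $\cC$. Thus $e_B=1$. But $e_B\ge|B|-2\ge2$.
\end{proof}

\begin{proposition}\label{prop:spare}
For every large $2$-face $\Pi$, the relative interior of $\cone(\Pi)$ contains a spare point.
\end{proposition}

\begin{proof}
We work in the plane of $\Pi$. The triangulation $\Sigma$ restricts to a triangulation of $\Pi$ whose vertices all lie on $\partial\Pi$. The set $\sigma\cap\Pi$ has at most three elements.

The polygon $\Pi$ has an interior lattice point. To see this, take a convex lattice pentagon of least area inside $\Pi$. Two of its vertices are congruent modulo $2$, and by minimality their midpoint is not on an edge of the pentagon.

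An interior lattice point of $\Pi$ on an edge of $\Sigma$ is a box point with $\mu\ge2$, so it is spare. We may therefore assume that every interior lattice point is interior to a triangle of $\Sigma$. If $y$ is interior to a triangle with vertices $a_1,a_2,a_3$, then
\[
y^*\coloneqq a_1+a_2+a_3-y
\]
is a box point of degree $2$ in the interior of the cone over that triangle. Distinct points $y$ give distinct points $y^*$. It suffices to find $y$ with $y^*\notin\cN_\sigma$.

\medskip
\noindent\emph{Case 1: some interior lattice point lies in a triangle $\tau$ with a vertex $v\in\sigma$.} Use coordinates at $v$, and write $\psi_\tau=1-\alpha_1\xi_1-\alpha_2\xi_2$ on $\Pi$, with $\alpha_i\ge0$. The given point has $\xi_1,\xi_2\ge1$ and $\psi_\tau>0$, so $\alpha_1+\alpha_2<1$. Hence the neighbors $v'=(1,0)$ and $v''=(0,1)$ lie in $\sigma$, and $\sigma\cap\Pi=\{v,v',v''\}$.

By smoothness, the other neighbors of $v'$ and $v''$ in $\Pi$ have the form $a=(k,1)$ and $a'=(1,l)$. Since $\Pi$ is not a triangle, we have $k,l\ge1$, so $a,a'\notin\sigma$. Thus $\psi_\tau(a)\le0$ and $\psi_\tau(a')\le0$, which forces $k,l\ge2$ and $\alpha_1,\alpha_2>0$.

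In particular $\psi_\tau<1$ at $v'$ and $v''$, so the other two vertices of $\tau$ lie on the line $\psi_\tau=0$. This line meets $\Pi$ in a segment with one end in $(v',a]$ and the other in $(v'',a']$. The segment contains two points of $A\subseteq\partial\Pi$ (we write $A$ for $A\cap\Pi$ here), so its ends belong to $A$ and are $a$ and $a'$.

Consider the lattice point $y=(1,l-1)=a'+v-v''$. It satisfies
\[
0<\psi_\tau(y)=\alpha_2<1-\alpha_1=\psi_\tau(v').
\]
If $[a,a']$ were an edge of $\Pi$, smoothness at $a$ would put $v'$ at lattice distance $1$ from it, contrary to this inequality. So $[a,a']$ is a diagonal and $\tau=\conv(v,a,a')$. The barycentric coordinates of $y$ at $v,a,a'$ are
\[
\alpha_2,\qquad \frac1{kl-1},\qquad\frac{kl-k-1}{kl-1},
\]
which are all positive. Then $y^*=a+v''$ lies in $Q$, so it is not a hole.

\medskip
\noindent\emph{Case 2: no interior lattice point lies in such a triangle.} Let $B=(A\cap\Pi)\setminus\sigma$. Then $\conv(B)$ is a polygon with an interior lattice point. It is the cell of height $0$ in the subdivision of $\Pi$, so it is a union of triangles of $\Sigma$.

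Suppose $|B|\ge4$. The interior lattice points $y$ of $\conv(B)$ give $h_2(B)$ points $y^*\in\cone(B)$. By Lemma~\ref{lem:planar}, one of them is not $B$-minimal. A point of $A\setminus\sigma$ can be subtracted from it within $\Qb$, so it is not $\sigma$-rigid.

Suppose $|B|=3$. The points of $B$ cut $\partial\Pi$ into three open arcs, which carry at most three further points of $A$, all in $\sigma$. Three consecutive points of $A$ on $\partial\Pi$ are collinear or span a unimodular triangle. So at most one arc carries no point of $A$, and therefore some arc carries exactly one point $v\in\sigma$. In coordinates at $v$ we have $B=\{(1,0),(0,1),w\}$. Both coordinates of $w$ are at least $2$, since $\conv(B)$ has an interior lattice point. Then $y=(1,1)$ is interior to $\conv(B)$, and $y^*=v+w$ lies in $Q$.
\end{proof}

\section{Smooth toric varieties: Proof of Theorem~\ref{thm:main}}\label{sec:proof}

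We need $s-1$ spare points, and $s\le d$. The following count supplies them.

\begin{lemma}\label{lem:faces}
A simple $d$-polytope with a large $2$-face has at least $d-1$ large $2$-faces.
\end{lemma}

\begin{proof}
A large face $\Pi$ lies in $d-2$ faces of dimension $3$, any two of which meet exactly in $\Pi$. So it suffices to show that a simple $3$-polytope with a large facet $\Pi$ has a second one.

Let $x_1,\dots,x_k$ be the vertices of $\Pi$ in cyclic order, and let $y_i$ be the vertex outside $\Pi$ that is joined to $x_i$ by an edge. We may assume that every facet adjacent to $\Pi$ has at most four vertices. Then $y_i$ and $y_{i+1}$ are equal or adjacent. If $y_i=y_j$ with $i\ne j$, then $x_i$ and $x_j$ are consecutive, since the two edges at $y_i$ span a facet that meets $\Pi$ in an edge.

Suppose $y_2=y_3$. Then $y_1$ and $y_4$ differ from $y_2$, so each is the third vertex adjacent to $y_2$. Hence $y_1=y_4$, which is impossible for $k\ge5$. By symmetry, all the $y_i$ are distinct. The polytope is then combinatorially a prism over $\Pi$, and its other base is large.
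\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:criterion}, it suffices to prove \eqref{eq:count} for each affinely independent set $\sigma$ of vertices. If $P$ has no large $2$-face, this is Proposition~\ref{prop:simplices}(2). So assume that $P$ has $f\ge1$ large $2$-faces.

Let $A_0\subseteq A$ consist of the vertices of $P$ and their neighbors. Then $X_{A_0}$ is smooth and has the same polytope. We have
\[
\delta(A_0)=\delta(A)+|A\setminus A_0|,\qquad \cN_\sigma(A)\sqcup(A\setminus A_0)\subseteq\cN_\sigma(A_0).
\]
Section~\ref{sec:smooth} applies to $A_0$. The spare points given by Proposition~\ref{prop:spare} are distinct for distinct faces, so \eqref{eq:spare} yields $|\cN_\sigma(A_0)|\le\delta(A_0)-f$. Therefore
\begin{equation}\label{eq:final}
|\cN_\sigma(A)|\le\delta(A)-f.
\end{equation}
By Lemma~\ref{lem:faces}, $f\ge d-1\ge s-1$. This proves \eqref{eq:count}.
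\end{proof}

\begin{remark}\label{rem:strict}
Combining \eqref{eq:final} with Proposition~\ref{prop:chain} and Lemma~\ref{lem:reg} gives more. If $X$ is smooth and $P$ has $f\ge1$ large $2$-faces, then
\[
\reg X\le\deg X-\codim X+s-f.
\]
So a smooth toric variety can attain equality in \eqref{eq:EG} only if $f=0$, or if $f=d-1$ and $s=d$.
\end{remark}

\section{Future work}\label{sec:future}

The authors of \cite{CPS} ask which toric varieties attain equality in \eqref{eq:EG}, and they list the smooth ones of codimension $2$. Their list and Remark~\ref{rem:strict} suggest the following answer in all codimensions.

\begin{conjecture}
A smooth projective toric variety that attains equality in \eqref{eq:EG} either has degree at most $\codim X+2$ or is an isomorphic projection of a rational normal scroll.
\end{conjecture}

The reduction of Section~\ref{sec:reduction} is valid for every normal toric variety. The obstacle in the remaining cases is Lemma~\ref{lem:star}, whose proof uses smoothness at both ends of an edge of length $1$. A positive answer to the next question would prove Conjecture~\ref{conj:EG} for all normal toric varieties, and in particular for all very ample polytopes.

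\begin{question}
Does \eqref{eq:count} hold whenever $X_A$ is normal?
\end{question}

\end{document}
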